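\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Pf}{\noindent{\bf Proof: }}
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Singular solutions of $\Delta u+u^p=0$\\ beyond the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct positive weak solutions of $\Delta u+u^p=0$ which vanish on the boundary of an arbitrary smooth bounded domain in $\RR^n$. For every $p>n/(n-2)$, any closed set of locally positive $(n-\frac{2p}{p-1})$-dimensional measure is the singular set of a stable solution. For every $p\ge n/(n-2)$, any nonnegative supersolution is an $L^1$ limit of solutions. Finally, for $p$ in an interval just above $(n+2)/(n-2)$ which depends only on $n$, every domain, the ball included, carries positive solutions of finite energy, and these may be singular everywhere. Thus Pohozaev's nonexistence theorem and partial regularity both fail for positive solutions in the energy space.
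\end{abstract}

\tableofcontents

\section{Introduction and statements of main results}

The known constructions of positive solutions of $\Delta u+u^p=0$ with a prescribed singular set and zero boundary values start from a model solution for which $p$ is subcritical or critical. We give three constructions which go past this restriction.

Let $\Omega\subset\RR^n$, $n\ge3$, be a smooth bounded domain, with Green operator $G$. The problem is
\begin{equation}
-\Delta u=u^p\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\del\Omega.
\label{eq:main}
\end{equation}
By a weak solution we mean a nonnegative $u\in L^1(\Omega)$ with $u=G(u^p)$. The equation then holds in distributions across the singularities, with no additional measure. We write $\sing(u)$ for the set of points of $\Omega$ near which $u$ is not essentially bounded; elsewhere $u$ is smooth. Set
\[
p_*=\frac{n+2}{n-2},\qquad \alpha=\frac2{p-1},\qquad d=n-2-\alpha=n-\frac{2p}{p-1}.
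\]

We begin with prescribed singular sets. There is no upper bound on the exponent, and no regularity is asked of the set.

\begin{theorem}
Let $p>n/(n-2)$, and let $\Sigma\ne\emptyset$ be a relatively closed subset of $\Omega$ such that $\HH^d(\Sigma\cap B)>0$ for every ball $B$ centred on $\Sigma$. Then (\ref{eq:main}) has infinitely many positive weak solutions $u\in L^p(\Omega)$ with $\sing(u)=\Sigma$. Given $\Lambda>0$, they can be chosen so that
\begin{equation}
\Lambda\int u^{p-1}\varphi^2\le\int|\nabla\varphi|^2\qquad\mbox{for all }\varphi\in C_c^\infty(\Omega).
\label{eq:stable}
\end{equation}
Conversely, if for every $\Lambda$ a set $\Sigma$ is the singular set of a weak solution satisfying (\ref{eq:stable}), then $\Sigma\cap B$ has Hausdorff dimension at least $d$ for every ball $B$ centred on $\Sigma$.
\label{th:set}
\end{theorem}

For $\Lambda=p$, condition (\ref{eq:stable}) is stability. Arbitrary closed singular sets were obtained by Pacard \cite{P1} for $p=n/(n-2)$, and by Chen and Lin \cite{CL} for
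\[
\frac n{n-2}<p<\frac{n+2\sqrt{n-1}}{n-4+2\sqrt{n-1}},
\]
which is part of the subcritical range. Mazzeo and Pacard \cite{MP} treated compact submanifolds of dimension $k$, where $n-\frac{2p+2}{p-1}<k\le d$. Theorem~\ref{th:set} removes their upper bound on $k$. When $p>5$ no integer $k$ satisfies their condition, and we know of no earlier nontrivial weak solution in a ball. For $p=p_*$ on the sphere, Li and Zhang \cite{LZ} have recently treated the closed sets of dimension less than $d$ with at least two points.

Our second result describes the closure of the set of all solutions. Let
\[
\cS=\{u\in L^1(\Omega)\cap L^p_{\rm loc}(\Omega):\ u\ge0,\ -\Delta u\ge u^p\mbox{ in distributions}\}.
\]
This set is convex, and it is closed in $L^1(\Omega)$ by Fatou's lemma.

\begin{theorem}
Let $p\ge n/(n-2)$. The weak solutions of (\ref{eq:main}) form a dense $G_\delta$ subset of $\cS$ in the $L^1$ topology. A generic element of $\cS$ is a weak solution which does not lie in $L^q(B)$ for any $q>p$ and any ball $B\subset\Omega$.
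\label{th:dense}
\end{theorem}

This is an $h$-principle: in the limit only the differential inequality survives. The range of $p$ is sharp, because for $p<n/(n-2)$ convergence in $\cS$ implies convergence in $L^p_{\rm loc}$. The proof also applies to the Yamabe equation.

\begin{corollary}
For every $n\ge3$, the equation $-\Delta u+\frac{n(n-2)}4u=u^{p_*}$ on $S^n$ has positive distributional solutions $u\in L^{p_*}(S^n)$ whose singular set is all of $S^n$.
\label{cor:sphere}
\end{corollary}

The question whether such solutions are smooth off a closed set of dimension at most $(n-2)/2$ goes back to Schoen and Yau \cite{SY}. Counterexamples were given for $n=4,6$ in \cite{P4} and for $n\ge9$ in \cite{CL}.

One might expect this flexibility to disappear in the energy space $H^1_0\cap L^{p+1}$. For $p\le p_*$ all solutions in that space are smooth. For $p\ge p_*$ there is no smooth positive solution in a star-shaped domain, by Pohozaev's identity \cite{Po}. For $p>p_*$, finite energy solutions which are stationary under variations of the domain are smooth off a closed set of dimension at most $n-\frac{2p+2}{p-1}$, by Pacard's theorem \cite{P2}. Our last result shows that neither of these two supercritical statements holds for all positive critical points of the energy.

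\begin{theorem}
There is $\delta_0>0$, depending only on $n$, with the following property. Let $p_*<p<p_*+\delta_0$, and let $B_1,B_2,\dots$ be a finite or infinite sequence of open balls in $\Omega$. Then (\ref{eq:main}) has a positive weak solution
\[
u\in H^1_0(\Omega)\cap L^{p+1}(\Omega)
\]
whose singular set is the closure in $\Omega$ of $\bigcup_k\Sigma_k$, where $\Sigma_k$ is a set of six points of $B_k$. Moreover $u\in L^q(\Omega)$ for all $q<n(p-1)/2$.

In particular, every $\Omega$ carries a positive finite energy solution with exactly six singular points, and another with $\sing(u)=\Omega$.
\label{th:energy}
\end{theorem}

The integrability is optimal, since $H^1$ solutions in $L^{n(p-1)/2}$ are smooth. The last assertion is a counterpart, for a scalar equation and positive solutions, of Rivi\`ere's everywhere discontinuous harmonic maps \cite{R}. Wang and Wei \cite{WW} obtained singular supercritical solutions in convex domains as limits of smooth ones. Those are stationary and have nonzero boundary values for the pure power equation. We do not know whether Theorem~\ref{th:energy} holds for all $p>p_*$.

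The first two theorems use no singular model solution. For Theorem~\ref{th:set} we add to the equation a source near $\Sigma$ which is switched off wherever a maximal function of $u$ exceeds a threshold. This is a nonlinear version of Frostman's lemma, and the source disappears in the limit. Countably many such solutions are then superposed, as radial ones are in \cite{P1,CL}. For Theorem~\ref{th:dense} we concentrate the excess $-\Delta u-u^p$ until the nonlinear term absorbs a fixed fraction of it, and we conclude by a Baire argument of the kind used in \cite{DS}.

Theorem~\ref{th:energy} is proved by gluing dipoles, that is, conformal images of the cylinder with two nearby singular points. Such two-ended pieces were used for $p=p_*$ in \cite{MPU}. The defect caused by $p>p_*$ turns out to have the sign opposite to that of the interaction between dipoles, so that three dipoles can balance. A similar balance for smooth bubbles, in domains with a hole, was found in \cite{DFM}.

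Section 2 contains some potential estimates. Theorem~\ref{th:set} is proved in \S3 and Theorem~\ref{th:dense} in \S4. The remaining sections, which can be read independently, prove Theorem~\ref{th:energy}. We study a single dipole, build approximate solutions, perturb them to exact ones, and let the number of dipoles tend to infinity.

\section{Function spaces and potential estimates}

In this section and the next, $p>n/(n-2)$, so that $d>0$. We denote by
\[
If(x)=c_n\int_\Omega|x-y|^{2-n}f(y)\,dy,\qquad x\in\RR^n,
\]
the Newtonian potential of $1_\Omega f$, and we use the same notation for measures on $\overline\Omega$. Let $\langle u\rangle_{x,r}$ be the mean of $u$ over $B_r(x)$, and put
\[
\MM u(x)=\sup_{r>0}r^\alpha\langle|u|\rangle_{x,r},\qquad [u]=\sup_{\RR^n}\MM u.
\]
If $g\ge0$, testing $-\Delta Ig=1_\Omega g$ against a cutoff function gives
\begin{equation}
\int_{B_r(x)\cap\Omega}g\le C\,[Ig]\,r^d.
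\label{eq:morrey}
\end{equation}

The first lemma is an a priori form of the Morrey space regularity criteria of \cite{P3}.

\begin{lemma}
There are $\e_0>0$ and $C_1\ge1$, depending on $n$ and $p$, such that the following hold for every continuous $u\ge0$ on $\RR^n$ with $[u]\le\e_0$.
\begin{enumerate}
\item[(a)] If $-\Delta u\le u^p$ in $B_R(x)$, then $u(x)\le C_1\langle u\rangle_{x,R}$.
\item[(b)] If $u\to0$ at infinity and $-\Delta u\le u^p+b$ in $\RR^n$, with $b\ge0$ constant, then $u^p\le b$.
\end{enumerate}
\label{le:reg}
\end{lemma}
\Pf Let $C_2=2^{\alpha p}>2$. Suppose that $M=u(y)>0$, and set $r=(C_2M^{p-1})^{-1/2}$. We claim that $-\Delta u\le C_2M^p$ cannot hold throughout $B_r(y)$. If it did, the mean value inequality would give
\[
M\le\e_0r^{-\alpha}+\frac{C_2M^pr^2}{2n}=\Big(\e_0C_2^{\alpha/2}+\frac1{2n}\Big)M,
\]
which is false for small $\e_0$. Applied at a maximum point of $u$, the claim proves (b).

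For (a), we may assume $u(x)>0$. Let $y$ maximize $(R-|y-x|)^\alpha u(y)$ on $B_R(x)$, and let $2s=R-|y-x|$. Then $u\le2^\alpha M$ on $B_s(y)$. The claim forces $s<r$, whence $s^\alpha M\le1$. It follows that $u^{p-1}\le CR^{-2}$ on $B_{R/2}(x)$. The local maximum estimate for $-\Delta u\le CR^{-2}u$ now gives (a). \QED

\begin{lemma}
Let $\sigma$ be a positive measure with $\sigma(B_r(x))\le r^d$ for all balls. For $g\ge0$ and $\lambda>0$,
\[
\sigma\{\MM(Ig)>\lambda\}\le C\lambda^{-1}\int_\Omega g.
\]
\label{le:weak}
\end{lemma}
\Pf Extend $g$ by zero. Summing over dyadic annuli,
\[
r^\alpha\langle Ig\rangle_{x,r}\le Cr^\alpha\int\max(r,|x-y|)^{2-n}g(y)\,dy\le C\sum_{k\ge0}2^{-k\alpha}\,\sup_{s>0}s^{-d}\int_{B_s(x)}g.
\]
So each point of the set in question is the centre of a ball $B_s$ with $\int_{B_s}g>c\lambda s^d$. Vitali's covering lemma finishes the proof. \QED

Fix $\gamma$ with $\max(0,2-p)<\gamma<1/p$. The next estimate uses Hedberg's splitting of the potential \cite[\S3.1]{AH}.

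\begin{lemma}
Let $V>0$ be superharmonic on $\RR^n$, with $\int_{B_r(x)\cap\Omega}V^p\le\tau^pr^d$ for all balls. Then
\[
I(V^{p-1+\gamma})\le C\tau^{p-1}V^\gamma.
\]
\label{le:hedberg}
\end{lemma}
\Pf Write $q=p-1+\gamma=b+p(1-b)$, where $b=\frac{1-\gamma}{p-1}\in(\frac1p,1)$. We have $\langle V\rangle_{x,r}\le V(x)$ and $\langle1_\Omega V^p\rangle_{x,r}\le C(\tau r^{-\alpha})^p$. By H\"older's inequality,
\[
\langle1_\Omega V^q\rangle_{x,r}\le C\min\big\{V(x)^b(\tau r^{-\alpha})^{p(1-b)},\ (\tau r^{-\alpha})^q\big\}.
\]
Now $I(V^q)(x)=C\int_0^\infty\langle1_\Omega V^q\rangle_{x,r}\,r\,dr$. Assuming $V(x)<\infty$, define $r_0$ by $\tau r_0^{-\alpha}=V(x)$. Use the first bound for $r<r_0$ and the second for $r>r_0$. Both integrals converge, since
\[
2-\alpha p(1-b)=\alpha(pb-1)>0,\qquad 2-\alpha q=-\alpha\gamma<0.
\]
Their sum is $Cr_0^2V(x)^q=C\tau^{p-1}V(x)^\gamma$. \QED

\section{Solutions with prescribed singular set}

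\subsection{A nonlinear Frostman lemma}

We use three classical facts.
\begin{itemize}
\item A compact set of positive $\HH^d$ measure contains a compact set $K$ with $0<\HH^d(K)<\infty$ \cite[Chapter 8]{Ma}.
\item Such a set $K$ carries a nonzero measure $\sigma$ with $\sigma(B_r(x))\le r^d$ for all balls \cite[Theorem 8.8]{Ma}.
\item Such a set $K$ has zero Bessel capacity $C_{2,p/(p-1)}$. Equivalently, it carries no nonzero positive measure whose Newtonian potential is in $L^p$ near $K$ \cite[Theorems 5.1.9 and 2.2.7]{AH}.
\end{itemize}
The role of this capacity in removing singular measures goes back to Baras and Pierre \cite{BP}.

\begin{proposition}
Let $K\subset\Omega$ be compact, with $0<\HH^d(K)<\infty$. For every small $\e>0$ there is an unbounded positive function $u$ on $\RR^n$ such that
\[
u=I(u^p),\qquad [u]\le C\e,\qquad u\le C\e\dist(\cdot,K)^{-\alpha},
\]
where $C$ depends only on $n$ and $p$.
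\label{pr:frostman}
\end{proposition}
\Pf Take $\sigma$ as above, and let $\sigma_j$ be its mollification at scale $1/j$. For large $j$ we have $\sigma_j\in C_c^\infty(\Omega)$, and $\sigma_j\,dx$ obeys the same growth bound as $\sigma$. Put $A=2^{n+1}C_1$ and assume $A\e\le\e_0$. On $C(\overline\Omega)$ define
\[
Tg=(Ig)_+^p+j\,\sigma_j\,\big(\e-\MM(Ig)\big)_+.
\]
We have $|Ig|+|\nabla Ig|\le C\|g\|_\infty(1+|x|)^{2-n}$, and hence $[Ig]+[\nabla Ig]\le C\|g\|_\infty$. The function $\MM(Ig)$ has Lipschitz constant at most $[\nabla Ig]$. Thus $T$ is continuous and compact.

Suppose that $g=\lambda Tg$ with $0\le\lambda\le1$, and that $u=Ig$ satisfies $[u]\le A\e$. Then $u$ is nonnegative and superharmonic. Lemma~\ref{le:reg}(b) gives $\|g\|_\infty\le2j\e\|\sigma_j\|_\infty$.

We claim that in fact $[u]\le A\e/2$. Off the closed set $F=\{\MM u\le\e\}$ we have $-\Delta u\le u^p$. This set is not empty, for otherwise Lemma~\ref{le:reg}(b) would give $u=0$. Fix $x$ and let $R=\dist(x,F)$. If $r\ge R$, then $B_r(x)\subset B_{2r}(y)$ for some $y\in F$, so
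\[
r^\alpha\langle u\rangle_{x,r}\le2^n\e.
\]
If $r<R$, superharmonicity and Lemma~\ref{le:reg}(a) give
\[
r^\alpha\langle u\rangle_{x,r}\le R^\alpha u(x)\le C_1R^\alpha\langle u\rangle_{x,R}\le2^nC_1\e.
\]
This proves the claim.

Consequently $g=\lambda Tg$ has no solution on the boundary of the bounded open set
\[
\{g:\ [Ig]<A\e,\ \|g\|_\infty<2j\e\|\sigma_j\|_\infty+1\}.
\]
By the Leray--Schauder theorem, $T$ has a fixed point $g_j$ in this set. Let $u_j=Ig_j$.

By (\ref{eq:morrey}), the integrals $\int g_j$ are bounded. Hence $\int(\e-\MM u_j)_+\sigma_j=O(1/j)$. For large $j$ the set $\{\MM u_j>\e/2\}$ therefore carries at least half of the mass of $\sigma_j$. Lemma~\ref{le:weak} gives
\[
\int_\Omega g_j\ge c\,\e\,\sigma(K).
\]

Along a subsequence, $g_j\,dx$ converges weakly to a nonzero measure $\nu$ on $\overline\Omega$, and $u_j\to u=I\nu$ in $L^1_{\rm loc}(\RR^n)$ and almost everywhere. By Lemma~\ref{le:reg}(a),
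\[
u_j\le C_1A\e\dist(\cdot,\operatorname{supp}\sigma_j)^{-\alpha}.
\]
So $u$ satisfies the two stated bounds. By Fatou's lemma, and by bounded convergence away from $K$, we have $\nu=1_\Omega u^p\,dx+\nu'$ with $\nu'\ge0$ supported in $K$. Since $I\nu'\le u\in L^p(\Omega)$, the third fact above gives $\nu'=0$. Thus $u=I(u^p)$ and $u>0$. If $u$ were bounded, it would be continuous and would vanish by Lemma~\ref{le:reg}(b). \QED

\subsection{Superposition}

We now prove the existence part of Theorem~\ref{th:set}. Choose balls $B_i\Subset\Omega$, $i\ge1$, centred on $\Sigma$, such that every ball centred on $\Sigma$ contains one of them. Fix a small $\tau>0$. We define functions $u_i=I(u_i^p)$ inductively, writing $U_0=0$ and
\[
U_i=u_1+\dots+u_i,\qquad V_i=\tau+U_i,\qquad E_i=U_i^p-U_{i-1}^p-u_i^p\ge0.
\]

If $U_{i-1}$ is unbounded on $B_i$, let $u_i=0$. Otherwise apply Proposition~\ref{pr:frostman} to a compact set $K_i\subset\Sigma\cap B_i$. By (\ref{eq:morrey}), we can take $\e$ so small that
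\begin{equation}
\begin{gathered}
\int_{B_r(x)\cap\Omega}u_i^p\le(2^{-i}\tau)^pr^d\quad\mbox{for all balls},\\
u_i\le2^{-i}\dist(\cdot,\Sigma)^{-\alpha},\qquad u_i\le2^{-i-2}\tau\quad\mbox{off }B_i.
\end{gathered}
\label{eq:pieces}
\end{equation}
By Minkowski's inequality, Lemma~\ref{le:hedberg} then applies to $V_i$, with $C\tau$ in place of $\tau$ and $C$ independent of $i$. We can also arrange that
\begin{equation}
I(E_i)\le2^{-i-2}\tau^{1-\gamma}V_i^\gamma.
\label{eq:inter}
\end{equation}
Indeed, let $M=\tau+\sup_{B_i}U_{i-1}$. For every $L>0$,
\[
E_i\le pV_i^{p-1}\min(U_{i-1},u_i)\le pML^{-\gamma}V_i^{p-1+\gamma}+pL^{p-1}\min(M,u_i).
\]
For large $L$, Lemma~\ref{le:hedberg} bounds the potential of the first term by half of the right side of (\ref{eq:inter}). With $L$ fixed, the second term tends to zero in $L^n(\Omega)$ as $\e\to0$, so its potential tends to zero uniformly. This proves (\ref{eq:inter}).

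Now set
\[
U=\sum u_i,\qquad V=\tau+U,\qquad \Phi=\tau^{1-\gamma}V^\gamma,\qquad E=\sum E_i=U^p-\sum u_i^p.
\]
Then $\tau\le\Phi\le V$. The function $U$ is unbounded on every $B_i$ and locally bounded on $\Omega\setminus\Sigma$. In $\Omega$ we have $U=G(\sum u_i^p)+H$, where $H$ is harmonic and $0\le H\le\tau/4$ by (\ref{eq:pieces}). Thus $u=U+w$ solves $u=G(u_+^p)$ exactly when
\begin{equation}
w=-H+G(E)+G\big((U+w)_+^p-U^p\big).
\label{eq:w}
\end{equation}
By (\ref{eq:inter}), $G(E)\le\Phi/4$. By Lemma~\ref{le:hedberg},
\[
\Psi:=I(V^{p-1}\Phi)\le C\tau^{p-1}\Phi.
\]
For $|w|\le\Phi$, the derivative of $(U+w)_+^p$ in $w$ is at most $p(2V)^{p-1}$. Hence, for small $\tau$, the right side of (\ref{eq:w}) maps $\{|w|\le\Phi\}$ to itself and is a contraction in the norm $\|w/\Phi\|_\infty$.

The fixed point gives a weak solution with $U-\Phi\le u\le2V$. Since $\gamma<1$, its singular set is $\Sigma$; in particular $u>0$. Since $\|u\|_{L^p}\le C\tau$, letting $\tau\to0$ gives infinitely many solutions. Finally, the positive superharmonic function $\Psi$ satisfies $\int(-\Delta\Psi/\Psi)\varphi^2\le\int|\nabla\varphi|^2$. As $-\Delta\Psi/\Psi\ge c\,\tau^{1-p}u^{p-1}$ in $\Omega$, condition (\ref{eq:stable}) holds for small $\tau$. \QED

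\subsection{The lower bound on the dimension}

For the converse we use test functions like those of Farina \cite{F}. Suppose that $\dim(\Sigma\cap B)<d$ for a ball $B\Subset\Omega$ centred on $\Sigma$. Choose $b_0\in(0,1)$ so small that
\[
\dim(\Sigma\cap B)<n-q,\qquad q=\frac{2(p+b_0)}{p-1}.
\]
Compact subsets of $\Sigma\cap B$ then have zero $W^{1,q}$ capacity. Put $b_1=n(p-1)/2$.

Let $h$ be a positive locally Lipschitz function on $(0,\infty)$ with $b_0\le th'(t)/h(t)\le b_1$. Let $\eta$ be Lipschitz with compact support in $B\setminus\Sigma$. Testing the equation with $h(u)\eta^2$ gives
\[
\int h'(u)|\nabla u|^2\eta^2\le2\int u^ph(u)\eta^2+\frac4{b_0}\int uh(u)|\nabla\eta|^2.
\]
Now insert $\varphi=(uh(u))^{1/2}\eta$ in (\ref{eq:stable}). The square of the derivative of $(th(t))^{1/2}$ is at most $(1+b_1)^2h'/(4b_0)$. So if $\Lambda$ is large in terms of $b_0$ and $b_1$, we obtain
\begin{equation}
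\int u^ph(u)\eta^2\le\int uh(u)|\nabla\eta|^2.
\label{eq:farina}
\end{equation}

Take $h=t^{b_0}$ and $\eta=\xi^{q/2}$ with $\xi\ge0$. H\"older's inequality gives $\int u^{p+b_0}\xi^q\le C\int|\nabla\xi|^q$. Since the capacity vanishes, $u\in L^{p+b_0}_{\rm loc}(B)$.

Next take $h=\min(t^b,Lt^{b_0})$ with $b_0\le b\le b_1$. Then $uh(u)\in L^{q/(q-2)}_{\rm loc}(B)$, so (\ref{eq:farina}) extends to all $\eta\in C_c^\infty(B)$. Letting $L\to\infty$, we see that $u\in L^{1+b}_{\rm loc}(B)$ implies $u\in L^{p+b}_{\rm loc}(B)$. After finitely many steps $u\in L^{p+b_1}_{\rm loc}(B)$. The usual bootstrap then makes $u$ smooth in $B$, a contradiction. Theorem~\ref{th:set} is proved. \QED

\section{Approximation of supersolutions}

Here $p\ge n/(n-2)$. Let $\zeta=G1$. By the Riesz decomposition, $u-G(u^p)$ is nonnegative and superharmonic for every $u\in\cS$. Hence
\[
D(u)=\int_\Omega\big(u-G(u^p)\big)=\int_\Omega u-\int_\Omega u^p\zeta
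\]
is nonnegative on $\cS$ and vanishes exactly on the weak solutions. By Fatou's lemma it is upper semicontinuous.

Let $\cS_0$ be the set of $u\in\cS\cap C^\infty(\overline\Omega)$ which vanish on $\del\Omega$. This set is dense in $\cS$. To see this, let $P_t$ be the Dirichlet heat semigroup and $v=u-G(u^p)$. Then $P_tu\to u$ in $L^1$ as $t\to0$, and $P_tv$ is nonincreasing in $t$. By Jensen's inequality,
\[
-\Delta P_tu=P_t(u^p)-\del_tP_tv\ge(P_tu)^p,
\]
so $P_tu\in\cS_0$.

\begin{lemma}
There is $c=c(n,p)>0$ such that every $u\in\cS_0$ is the $L^1$ limit, as $\ell\to0$, of functions $u_\ell\in\cS$ with $\limsup D(u_\ell)\le(1-c)D(u)$.
\label{le:step}
\end{lemma}
\Pf Put $f=-\Delta u-u^p\ge0$, so that $D(u)=\int f\zeta$. Consider the balls inscribed in those cubes of a grid of side $2\ell$ which lie in $\Omega$. Let $B$ be one of them, with $f_B:=\inf_Bf>0$. Take its centre as the origin and set $m=f_B|B|$. For $0<\lambda\le\ell$ define
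\[
V=\frac n2c_nm\max(|x|,\lambda)^{2-n},\qquad
\nu=p2^{p-1}\big(V^p+\|u\|_\infty^{p-1}V\big)1_B.
\]
For every $\lambda$ we have $\int_BV\le Cm\ell^2$. For $\lambda=\ell$ we also have $\int_BV^p\le Cmf_B^{p-1}\ell^{2p}$, so that $\int\nu<m$ if $\ell$ is small. As $\lambda\to0$ we have $\int\nu\to\infty$, because $p\ge n/(n-2)$. Fix $\lambda$ so that $\int\nu=m$.

By Newton's theorem, $I\nu\le c_nm|x|^{2-n}$. Since $\nu$ is constant on $B_\lambda$, also $I\nu\le I\nu(0)\le\frac n2c_nm\lambda^{2-n}$. Thus $I\nu\le V$. Let
\[
w_B=I(\nu-f_B1_B).
\]
This function vanishes outside $B$. It is nonnegative because $\nu$ is radially nonincreasing. From $0\le w_B\le V$ we get $(u+w_B)^p-u^p\le\nu$. Therefore, in $B$,
\[
-\Delta(u+w_B)=u^p+(f-f_B)+\nu\ge(u+w_B)^p.
\]
The balls are disjoint, so $u_\ell=u+\sum_Bw_B$ lies in $\cS$. Moreover $\|u_\ell-u\|_{L^1}=O(\ell^2)$.

Choose $r_0$ with $\int_{B_{r_0}}\nu=m/2$. On $B\setminus B_{r_0}$, Newton's theorem gives $w_B\ge V/n-Cf_B\ell^2$. Also
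\[
p2^{p-1}\int_{B\setminus B_{r_0}}V^p=\frac m2-O(m\ell^2).
\]
So for small $\ell$ we have $\int w_B^p\ge c'm$, with $c'=c'(n,p)>0$. Since $(u+w_B)^p\ge u^p+w_B^p$,
\[
D(u_\ell)\le D(u)+O(\ell^2)-c'\sum_B|B|\,\inf_Bf\,\inf_B\zeta.
\]
The sum converges to a positive dimensional constant times $\int f\zeta$. \QED

\noindent{\bf Proof of Theorem~\ref{th:dense}:} Let $\mathcal O\subset\cS$ be open and nonempty. By upper semicontinuity, $D$ has the same infimum $D_0$ on $\mathcal O$ and on $\mathcal O\cap\cS_0$. Lemma~\ref{le:step} gives $D_0\le(1-c)D_0$, so $D_0=0$. The open sets $\{D<1/k\}$ are therefore dense. By Baire's theorem, $\{D=0\}$ is a dense $G_\delta$.

For $q>p$, $M>0$ and a ball $B\Subset\Omega$, the set $\{u\in\cS:\|u\|_{L^q(B)}\le M\}$ is closed. A point of its interior would be a limit of solutions in $L^p(B)$, and so would solve the equation in $B$. But if $\tau>0$ is small, then for every $u\in\cS$ and $0<s<1$ the function $(1-s)u+s\tau\zeta$ is a strict supersolution. So the interior is empty. Countably many choices of $q$, $M$ and $B$ give the second assertion. \QED

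\noindent{\bf Proof of Corollary~\ref{cor:sphere}:} Repeat the argument with $L=-\Delta+\frac{n(n-2)}4$ in place of $-\Delta$, with $P_t=e^{-tL}$, and with the constant $\zeta=L^{-1}1$. The construction in Lemma~\ref{le:step} is local. We carry it out in a bounded region of a stereographic chart which carries at least half of $\int f$. There the inequality becomes $-\Delta\tilde u\ge\tilde u^{p_*}$, and the two integrals in $D$ acquire smooth positive weights. Nothing else changes. \QED

\section{Dipoles}

From now on $p=p_*+\delta$, with $\delta>0$ small. Set
\[
a=\frac{n-2}2,\qquad\omega=\sqrt{n-2},\qquad\beta=a-\alpha=\frac{a\delta}{p-1},\qquad k_p=a^2-\beta^2.
\]
As $\delta\to0$ we have $\beta/\delta\to a^2/2$ and $k_p(p-1)=\omega^2+O(\delta)$. We assume $\beta\le1/8$, so that $\alpha\ge3/8$. After multiplying $u$ by a constant, the equation reads $-\Delta u=k_pu^p$.

\subsection{The equation on the cylinder}

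A dipole with centre $\xi$, size $\mu>0$ and axis $e\in S^{n-1}$ has poles $P_\pm=\xi\pm\mu e$. Define
\[
t=\log\frac{|x-P_-|}{|x-P_+|},\qquad\rho=\frac{2\mu^2}{|x-P_+||x-P_-|},\qquad U=\mu^{-\alpha}\rho^a(\cosh t)^{-\beta}.
\]
If $r$ is the distance to the nearer pole, then
\begin{equation}
U\asymp r^{-\alpha}(1+r/\mu)^{-d}.
\label{eq:U}
\end{equation}

An inversion centred at $P_-$ shows that $\RR^n\setminus\{P_\pm\}$, with the metric $(\rho/\mu)^2|dx|^2$, is the unit cylinder $Z=\RR\times S^{n-1}$ with one point $z_\infty=(0,\theta_0)$ removed. In the coordinates $(t,\theta)$,
\[
\rho=\cosh t-\theta\cdot\theta_0.
\]
Conformal covariance gives
\begin{equation}
-\Delta(\rho^aw)=\mu^{-2}\rho^{a+2}(-\Delta_Z+a^2)w.
\label{eq:conf}
\end{equation}

Let $\kappa$ be a bounded function, and put $\chi=(\rho/\cosh t)^{a\delta}$. By (\ref{eq:conf}), the equation $-\Delta(Uv)=k_p\kappa(Uv)^p$ is equivalent to
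\[
-\Delta_Zv+2\beta\tanh t\,\del_tv+\big(k_p+\beta(1+\beta)\sech^2t\big)v=k_p\kappa\chi v^p.
\]
With $v=1+\phi$ and $\mathcal L=-\Delta_Z-\omega^2$, this becomes
\begin{equation}
\mathcal L\phi=N(\phi)+k_p\chi(\kappa-1)(1+\phi)^p,
\label{eq:phi}
\end{equation}
where
\begin{equation}
\begin{split}
N(\phi)={}&k_p(\chi-1)(1+\phi)^p-\beta(1+\beta)(\sech^2t)(1+\phi)\\
&+\big(k_p(p-1)-\omega^2\big)\phi-2\beta\tanh t\,\del_t\phi\\
&+k_p\big((1+\phi)^p-1-p\phi\big).
\end{split}
\label{eq:N}
\end{equation}

\subsection{The linearization}

For $s\in\{2,n\}$ let
\[
X_s=(\cosh t)^{-1/4}W^{2,s}(Z),\qquad Y_s=(\cosh t)^{-1/4}L^s(Z),
\]
and put $X=X_2\cap X_n$ and $Y=Y_2\cap Y_n$. The space $X_n$ embeds in the bounded continuous functions, and $Y_s\subset L^1(Z)$.

The indicial roots of $\mathcal L$ are $\pm i\omega$ and $\pm\sqrt{l(l+n-2)-\omega^2}$, $l\ge1$. The latter have modulus at least $1$. Since $\pm1/4$ is not the real part of a root, $\mathcal L:X_s\to Y_s$ is Fredholm \cite{LM}. Separation of variables shows that it is injective, and that its range consists of the functions orthogonal to $\cos\omega t$ and $\sin\omega t$.

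Fix smooth compactly supported functions of $t$, with $\psi_0$ even and $\psi_1$ odd, such that $\int_Z\psi_0\cos\omega t=\int_Z\psi_1\sin\omega t=1$. We obtain bounded operators $\mathcal R:Y_s\to X_s$, which agree on $Y$, with
\begin{equation}
\mathcal L\mathcal Rf=f-\Big(\int_Zf\cos\omega t\Big)\psi_0-\Big(\int_Zf\sin\omega t\Big)\psi_1.
\label{eq:R}
\end{equation}

\subsection{Two integrals}

We have $|\chi-1|\le C\delta|\log(\rho/\cosh t)|$, and this logarithm belongs to $Y$. Hence $\|\chi-1\|_Y\le C\delta$. The construction rests on the following two signs.

\begin{lemma}
The constants
\[
A_1=2^aa^2p_*\int_Z\rho^{-a}\cos\omega t,\qquad A_2=-\lim_{\delta\to0}\frac1\delta\int_ZN(0)\cos\omega t
\]
are both positive.
\label{le:signs}
\end{lemma}
\Pf By (\ref{eq:conf}), $\rho^{-a}$ is annihilated by $-\Delta_Z+a^2$ away from $z_\infty$. It decays exponentially, and it is comparable to $\dist(\cdot,z_\infty)^{2-n}$ near $z_\infty$. So it is a positive multiple of the Green function with this pole. Since $\cos\omega t$ has eigenvalue $a^2+\omega^2$ and equals $1$ at $z_\infty$, we get $A_1>0$.

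By dominated convergence,
\[
A_2=-\int_Z\Big(a^3\log\frac\rho{\cosh t}-\frac{a^2}2\sech^2t\Big)\cos\omega t.
\]
For fixed $\theta\ne\theta_0$, integrate the first term by parts twice in $t$. As $\omega^2=2a$, the terms in $\sech^2t$ cancel, leaving
\[
A_2=\frac{a^2}2\int_{S^{n-1}}\int_\RR(\del_t^2\log\rho)\cos\omega t\,dt\,d\theta.
\]
Write $\theta\cdot\theta_0=\cos\vartheta$, with $0<\vartheta\le\pi$. From the expansion
\[
\log\rho=|t|-\log2-2\sum_{l\ge1}l^{-1}e^{-l|t|}\cos l\vartheta,
\]
the inner integral equals
\[
2+4\omega^2\sum_{l\ge1}\frac{\cos l\vartheta}{l^2+\omega^2}=2\pi\omega\,\frac{\cosh\omega(\pi-\vartheta)}{\sinh\omega\pi},
\]
which is positive. \QED

We set $m_*=\sqrt{A_2/(2A_1)}$.

\section{Construction of approximate solutions}

\subsection{Configurations}

Fix a unit equilateral triangle with vertices $\xi_1,\xi_2,\xi_3$. The \emph{triple} with centre $y$ and scale $\e$ consists of three dipoles with centres $y+\e\xi_i$, and with sizes and axes
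\[
\mu_i=\e(\delta^{1/2}m_i)^{1/a},\qquad e_i=(\cos\varphi_i,\sin\varphi_i,0,\dots,0).
\]
The \emph{parameters} $m_i\in[m_*/2,2m_*]$ and $\varphi_i\in\RR/2\pi\mathbb Z$ are left free. As they vary, the poles of each dipole sweep out a closed planar annulus.

A \emph{configuration} is a finite family of triples whose annuli are pairwise disjoint and lie in $\Omega$. We number its dipoles by a single index, and write $j\sim i$ if $j\ne i$ belongs to the same triple as $i$. Each dipole has its own copy of $Z$, identified with a fixed one by translation, dilation and rotation through the angle $\varphi_i$. Norms and integrals carrying the index $i$ are taken on that copy.

Given $\phi_j\in X$ with $|\phi_j|\le1/2$, put $u_j=U_j(1+\phi_j)$ and $S=\sum u_j$. Let $H$ be the harmonic function in $\Omega$ equal to $S$ on $\del\Omega$, and define
\[
\kappa(\phi)=\frac{(S-H)_+^p}{\sum_ju_j^p}\quad\mbox{in }\Omega,\qquad\kappa(\phi)=0\quad\mbox{outside }\Omega.
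\]
We shall solve the system
\begin{equation}
-\Delta u_i=k_p\,\kappa(\phi)\,u_i^p\qquad\mbox{for all }i.
\label{eq:system}
\end{equation}
Summing over $i$ then shows that $u=S-H$ solves $-\Delta u=k_pu_+^p$ in $\Omega$.

Let $S^0,H^0,\kappa^0$ denote these functions when all $\phi_j=0$. In $\Omega$ put
\[
b_i=\frac{H^0+\sum_{j\ne i}U_j}{U_i},\qquad J_i=\frac{(S^0+H^0)^p}{\sum_jU_j^p}\,\min(1,b_i),
\]
and put $J_i=1$ outside $\Omega$. Then
\begin{equation}
|\kappa(\phi)-1|\le CJ_i,\qquad|\kappa(\phi)-\kappa(\phi')|\le CJ_i\max_j\|\phi_j-\phi_j'\|_\infty,
\label{eq:kappa}
\end{equation}
where $C$ depends only on $n$, and not on the number of dipoles.

To verify this, note that $H$ changes by at most $H^0\max_j\|\phi_j-\phi'_j\|_\infty$, by the maximum principle. Where $b_i\le1/10$, write $\kappa=(1+z_1)^p/(1+z_2)$, with
\[
z_1=\frac{S-H-u_i}{u_i},\qquad z_2=\sum_{j\ne i}(u_j/u_i)^p.
\]
Both quantities, and their Lipschitz constants in $\phi$, are $O(b_i)$. In the rest of $\Omega$, both $\kappa$ and its Lipschitz constant are bounded by a multiple of the first factor of $J_i$, and that factor is at least $1$. Outside $\Omega$ there is nothing to prove.

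\subsection{A single triple in $\RR^n$}

The \emph{model} is the triple with $y=0$ and $\e=1$, with $\Omega$ replaced by $\RR^n$ and $H$ by $0$.

\begin{lemma}
There are a constant $C_*$ and a function $\eta(\delta)$ tending to $0$ with $\delta$, both depending only on $n$, such that the model satisfies, for every $i$ and all values of the parameters,
\begin{equation}
\begin{gathered}
\|J_i\|_{Y_n}<\eta,\qquad\|J_i\|_{Y_2}<\eta\,\delta^{1/2},\qquad\|J_i\|_{L^1(Z)}<C_*\delta,\\
\Big|\frac{k_p}\delta\int_Z\chi(\kappa^0-1)\cos\omega t-A_1m_i\sum_{j\sim i}m_j\Big|<\eta.
\end{gathered}
\label{eq:adm}
\end{equation}
\label{le:model}
\end{lemma}
\Pf Let $g=\rho^{-a}(\cosh t)^{1/8}$. This function is integrable on $Z$ and is $O(e^{-3|t|/8})$ along the ends. Note that $\mu_j^\beta\to1$ as $\delta\to0$.

Where $|x-\xi_i|\le1/2$ we have $U_j\le C\delta^{1/2}$ for $j\ne i$, and so $b_i\le C\delta g$. Elsewhere $\rho^a\le C\delta$, and so $\delta g\ge c$. The first factor of $J_i$ is at most $3^{p-1}$. Hence
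\[
J_i\le C\min(1,\delta g).
\]
This gives the third estimate. By dominated convergence, $\|J_i\|_{Y_n}\to0$ and
\[
\delta^{-1}\|J_i\|_{Y_2}^2\le C\int_Z(\cosh t)^{1/2}g\min(1,\delta g)\to0.
\]

A fixed point of $Z\setminus\{z_\infty\}$ corresponds to a point $x$ which tends to $\xi_i$ as $\delta\to0$. There
\[
\frac{U_j}{U_i}=\delta\,\big(2^am_im_j\rho^{-a}+o(1)\big),\qquad
\frac{\kappa^0-1}\delta\to2^ap_*\rho^{-a}m_i\sum_{j\sim i}m_j.
\]
The last quotient is dominated by $Cg$, which yields the fourth estimate. All these limits are uniform in the parameters. \QED

\subsection{Adding a triple}

Call a configuration \emph{admissible} if (\ref{eq:adm}) holds, with the same $C_*$ and $\eta$, for all its dipoles and all values of the parameters. The empty configuration is admissible.

\begin{lemma}
Fix $\delta$ and an admissible configuration, and let $y\in\Omega$ lie outside its annuli. For all small $\e$, adding the triple with centre $y$ and scale $\e$ gives an admissible configuration.
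\label{le:add}
\end{lemma}
\Pf The new annuli shrink to $y$, so we do obtain a configuration. The parameter space is compact and the inequalities (\ref{eq:adm}) are strict. It is therefore enough to find the limits of their left sides when $\e\to0$ and the parameters converge. In this proof constants may depend on everything except $\e$ and the parameters.

By (\ref{eq:U}), $\max_{\del\Omega}U_j\le C\inf_\Omega U_j$ for every $j$. Hence $H^0\le CS^0$, and the first factor of $J_i$ is bounded.

Suppose that $i$ is an old dipole. The new functions $U_j$ tend to zero uniformly away from $y$, and so does their contribution to $H^0$. Thus $J_i$ and $\kappa^0$ converge almost everywhere on $Z$ to the corresponding functions for the old configuration.

Suppose that $i$ is a new dipole, and use the variable $x'=(x-y)/\e$. The rescaled domains exhaust $\RR^n$. The three new functions $\e^\alpha U_j$ are those of the model. The old functions $\e^\alpha U_j$, and also $\e^\alpha H^0$, tend to zero locally uniformly in $x'$. Thus $J_i$ and $\kappa^0$ converge almost everywhere to the functions of the model.

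In both cases, near the poles of $U_i$ the numerator of $b_i$ is $O(\mu_i^{-\alpha})$, while $U_i\asymp\mu_i^{-\alpha}e^{\alpha|t|}$. Therefore
\begin{equation}
J_i\le Ce^{-\alpha|t|}\quad\mbox{on }Z.
\label{eq:dom}
\end{equation}
Since $\alpha>1/4$, dominated convergence applies to all four quantities in (\ref{eq:adm}). \QED

\section{The fixed point argument}

\begin{proposition}
There is $\delta_0=\delta_0(n)>0$ such that, if $\delta<\delta_0$, then for every admissible configuration the system (\ref{eq:system}) has a solution, for some value of the parameters, with $\phi_i\in X$ and $|\phi_i|\le1/2$. The $i$-th equation holds away from the poles of $U_i$.
\label{pr:finite}
\end{proposition}

In the proof, all constants and all terms $o(\cdot)$, taken as $\delta\to0$, depend only on $n$.

\subsection{Solving modulo the cokernel}

Let $f_i(\phi)$ be the right side of (\ref{eq:phi}) for the $i$-th dipole, with $\kappa=\kappa(\phi)$. We first solve
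\begin{equation}
\phi_i=\mathcal Rf_i(\phi)\qquad\mbox{for all }i
\label{eq:proj}
\end{equation}
in the set $\max_i\|\phi_i\|_X\le r_0$. Here $r_0$ is small enough to ensure $|\phi_i|\le1/2$. From (\ref{eq:N}), (\ref{eq:kappa}) and $\|\chi-1\|_Y\le C\delta$ we obtain, for $s=2,n$,
\begin{align*}
\|f_i(\phi)\|_{Y_s}&\le C\big(\delta+\|J_i\|_{Y_s}\big)+C(\delta+r_0)\|\phi_i\|_{X_s},\\
\|f_i(\phi)-f_i(\phi')\|_Y&\le C(\delta+r_0+\eta)\max_j\|\phi_j-\phi'_j\|_X.
\end{align*}
Choose $r_0$ small and then $\delta$ small. The contraction principle gives a unique solution of (\ref{eq:proj}) in this set. By the first estimate and (\ref{eq:adm}), it satisfies
\[
\|\phi_i\|_X=o(1),\qquad\|\phi_i\|_{X_2}=o(\delta^{1/2}).
\]

For fixed $\phi$, the element $f_i(\phi)$ of $Y$ depends continuously on the parameters, by (\ref{eq:kappa}), (\ref{eq:dom}) and dominated convergence. Hence the solution depends continuously on them as well.

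\subsection{Choosing the parameters}

By (\ref{eq:R}), it remains to find parameters for which all the numbers
\[
\mathsf C_i=\frac1\delta\int_Zf_i(\phi)\cos\omega t,\qquad\mathsf S_i=\int_Zf_i(\phi)\sin\omega t
\]
vanish. From (\ref{eq:N}) and (\ref{eq:kappa}),
\[
\|f_i(\phi)-f_i(0)\|_{L^1}\le C\Big(\delta\|\phi_i\|_X+\|\phi_i\|_{L^2}^2+\|J_i\|_{L^1}\max_j\|\phi_j\|_\infty\Big)=o(\delta).
\]
Lemma~\ref{le:signs} and (\ref{eq:adm}) therefore give
\begin{equation}
\mathsf C_i=F_i(m)+o(1),\qquad F_i(m)=A_1m_i\sum_{j\sim i}m_j-A_2.
\label{eq:reduced}
\end{equation}

For one triple, the only positive zero of $(F_1,F_2,F_3)$ is $(m_*,m_*,m_*)$. The Jacobian there is the invertible matrix
\[
A_1m_*\begin{pmatrix}2&1&1\\1&2&1\\1&1&2\end{pmatrix}.
\]
Let $K$ be the number of dipoles and $Q=[m_*/2,2m_*]^K$. It follows that $F$ has exactly one zero in $Q$, and that this zero is nondegenerate. At any point of $\del Q$, some triple lies on the boundary of its own cube. So $\max_i|F_i|\ge c(n)>0$ on $\del Q$, whatever $K$ is. For small $\delta$, (\ref{eq:reduced}) shows that the segment from $\mathsf C$ to $F$ avoids the origin whenever $m\in\del Q$.

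The numbers $\mathsf S_i$ need not be computed, because of a symmetry. Replacing $\varphi_i$ by $\varphi_i+\pi$ exchanges the poles of the $i$-th dipole. This preserves $U_i$, $\rho$ and the cylindrical metric, and changes $t$ to $-t$. The operators $N$ and $\mathcal R$ are invariant under this change. By uniqueness, all the $\phi_j$ are unchanged as functions on $\RR^n$. Hence $\mathsf S_i$ changes sign, while the other $\mathsf S_j$ and all the $\mathsf C_j$ stay the same.

Thus $(\mathsf C,\mathsf S)$ is a continuous section of a vector bundle of rank $2K$ over $Q\times(\RR/\pi\mathbb Z)^K$. The bundle is the sum of a trivial bundle and $K$ M\"obius line bundles. The linear homotopy from this section to
\[
\big(F(m),\sin\varphi_1,\dots,\sin\varphi_K\big)
\]
has no zeros over $\del Q$. The latter section has exactly one zero, which is transverse. By homotopy invariance of the intersection number modulo $2$, the section $(\mathsf C,\mathsf S)$ has a zero. This proves Proposition~\ref{pr:finite}. \QED

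\section{The proof of Theorem~\ref{th:energy} completed}

Fix $\delta<\delta_0$. Since $n\ge3$, a finite union of closed planar annuli cannot cover a ball. Using Lemma~\ref{le:add}, we choose inductively centres $y_k\in B_k$ and scales $\e_k\le2^{-k}$ such that:
\begin{itemize}
\item the first $k$ triples form an admissible configuration;
\item the annuli of the $k$-th triple lie in $B_k$;
\item its three functions $U_j$ are at most $2^{-k}$ on $\del\Omega$.
\end{itemize}

Apply Proposition~\ref{pr:finite} to the first $k$ triples, and let $u^{(k)}=S-H$. Near its poles $u_i=O(r^{-\alpha})$ with $\alpha<n-2$, and $u_i^p$ is integrable. So (\ref{eq:system}) holds in distributions across the poles. Summing, $-\Delta u^{(k)}=k_p(u^{(k)})_+^p$ in $\Omega$. Also, $u^{(k)}$ is continuous near $\del\Omega$ and vanishes there. Hence $u^{(k)}=k_pG((u^{(k)})_+^p)$, and this function is positive. Since $0\le H\le5$,
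\begin{equation}
\frac12\sum_{j\le3k}U_j-5\le u^{(k)}\le\frac32\sum_{j\le3k}U_j.
\label{eq:twosided}
\end{equation}

By (\ref{eq:U}) and scaling,
\[
\|U_j\|_{L^q(\RR^n)}=C_q\,\mu_j^{n/q-\alpha}\qquad\mbox{for}\quad\frac n{n-2}<q<\frac n\alpha=\frac{n(p-1)}2.
\]
These norms are summable in $j$, uniformly in the parameters. The inequality $p+1<n/\alpha$ is equivalent to $p>p_*$, so $q=p+1$ is allowed. The Green potential $u^{(k)}$ therefore has finite energy. It lies in $H^1_0(\Omega)$, and
\[
\int_\Omega|\nabla u^{(k)}|^2=k_p\int_\Omega(u^{(k)})^{p+1}\le C,
\]
with $C$ independent of $k$. By (\ref{eq:twosided}), its singular set consists of the $6k$ poles. This proves the theorem for a finite sequence of balls.

For an infinite sequence, pass to a subsequence along which the parameters of each dipole converge, and $u^{(k)}\to u$ weakly in $H^1_0$ and almost everywhere. The $L^q$ bounds give strong convergence in $L^{p+1}$. So $u$ is a weak solution, and it belongs to $L^q$ for every $q<n(p-1)/2$.

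Let $\Sigma_k\subset B_k$ be the set of the six limiting poles of the $k$-th triple. The lower bound in (\ref{eq:twosided}) shows that $u$ is unbounded near each of these points; in particular $u>0$. By (\ref{eq:U}), $U_j\le C\mu_j^dr^{2-n}$, and $\sum_j\mu_j^d$ converges uniformly in the parameters. The poles of the $k$-th triple always lie within $C2^{-k}$ of $\Sigma_k$. The upper bound in (\ref{eq:twosided}) therefore shows that $u$ is locally bounded off the closure of $\bigcup_k\Sigma_k$. The function $k_p^{1/(p-1)}u$ is the required solution of (\ref{eq:main}).

Taking a single ball gives six singular points. Taking a countable base of balls of $\Omega$ gives $\sing(u)=\Omega$. \QED

\end{document}
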